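\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\RNC}{\mathsf{RNC}}
\newcommand{\CONGEST}{\mathsf{CONGEST}}
\newcommand{\Hist}{\mathcal{H}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}:}

\title{Maximal Acyclic Subgraphs in Parallel\\ via Rounding and Refilling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm that finds an inclusion-maximal acyclic subgraph of any directed graph, or equivalently a minimal feedback arc set, in polylogarithmic time with polynomially many processors. The parallel complexity of this task is one of the open problems in the 1995 book of Greenlaw, Hoover, and Ruzzo. The same bound holds for minimal feedback vertex sets, in directed and in undirected graphs. For all three problems, the fastest earlier algorithm that we know of is the generic one of Karp, Upfal, and Wigderson, which takes $\tilde O(\sqrt n)$ time on $n$ elements.

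\medskip
The main ingredient is a general reduction \emph{from maximality to approximation}. Suppose that in some independence system one can approximate, within a factor $\alpha$, the smallest deletion that lets a given set be added to a given independent set. Then an exactly maximal independent set can be found in $O(\alpha^2\log^4 n)$ rounds of such approximations. No assumption is made on the size or the number of minimal dependent sets. The reduction builds on the idea of Fischer, Ghaffari, and Kuhn [FOCS'17] of interleaving lossy rounding with refilling.

\medskip
The reduction also yields an $\RNC$ algorithm for minimal $k$-edge-connected spanning subgraphs, for arbitrary $k$, and a polylogarithmic-round $\CONGEST$ algorithm for maximal independent sets in hypergraphs, which answers a question of Kutten, Nanongkai, Pandurangan, and Robinson.
\end{abstract}

\newpage

\section{Introduction and Related Work}

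Ever since Karp and Wigderson~\cite{KW85} parallelized the search for a maximal independent set in a graph, a basic question has been which other greedy constructions have fast parallel substitutes. For some very simple constraints, the answer has remained unknown.

We use the CRCW PRAM model. A search problem is in $\NC$ if it can be solved in polylogarithmic time with polynomially many processors. It is in $\RNC$ if a randomized algorithm does so with high probability, meaning probability $1-n^{-c}$ for any desired constant $c$.

An \emph{independence system} on a finite set $V$ is a nonempty family of subsets of $V$, called independent, that is closed under taking subsets. A sequential algorithm finds a maximal independent set by trying the elements one at a time. In parallel, $\NC$ algorithms are known for particular systems, such as independent sets in graphs~\cite{KW85,Lub86,ABI86} and vertex sets that induce bipartite subgraphs~\cite{PV93}. For a general system on $n$ elements, Karp, Upfal, and Wigderson~\cite{KUW88} gave a randomized algorithm with $O(\sqrt n)$ rounds of independence tests. They also proved that $\tilde\Omega(n^{1/3})$ rounds are necessary if each round consists of polynomially many such tests.

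Acyclicity is a constraint for which nothing better has been known. It gives rise to three problems:
\begin{enumerate}
\item[(A)] In a directed graph, find a maximal set of arcs that contains no directed cycle.
\item[(B)] In a directed graph, find a maximal set of vertices that induces no directed cycle.
\item[(C)] In an undirected graph, find a maximal set of vertices that induces a forest.
\end{enumerate}
The complements of these sets are the minimal feedback arc sets and the minimal feedback vertex sets. The fourth variant, with edges of an undirected graph, is the spanning forest problem, which is in $\NC$. Greenlaw, Hoover, and Ruzzo list (A) among the open problems of their book, under the name \emph{Edge Maximal Acyclic Subgraph}. In our words:

\begin{quote}
\textsc{Open Problem} \cite[Appendix B]{GHR95}\quad Does a fast parallel algorithm exist for finding an edge-maximal acyclic subgraph of a directed graph?
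\end{quote}

Berger and Shor~\cite{BS90} find in parallel an acyclic subgraph that is large, but it need not be maximal. Greenlaw~\cite{Gre92} showed that simulating natural greedy algorithms for acyclic subgraphs is $\mathsf P$-complete. Chen and He~\cite{CH97} placed (C) in $\NC$ for planar graphs and for graphs without long induced paths, and left the general case open. One can view the cycles as the edges of a hypergraph and ask for a maximal independent set there. However, the algorithms of Kelsen~\cite{Kel92} and Harris~\cite{Har18} need an explicit list of the hyperedges, and their time bounds are polylogarithmic only for hyperedges of constant size. Cycles can be long, and there can be exponentially many.

\subsection{Our Contributions}

\para{Maximal Acyclic Subgraphs} We answer the question above positively, and we solve the two vertex versions as well.

\begin{theorem}\label{thm:acyclic}
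Problems (A), (B), and (C) are in $\RNC$. On inputs of size $n$, each can be solved with high probability in $O(\log^{16} n)$ time with polynomially many processors.
\end{theorem}

In particular, these problems are not $\mathsf P$-hard unless $\mathsf P\subseteq\RNC$. The exponent has not been optimized. Our algorithms are randomized, and we do not obtain membership in $\NC$.

\para{Maximality from Approximation} Theorem~\ref{thm:acyclic} follows from a statement about all independence systems. Throughout, $n\ge2$ is a known upper bound on $|V|$, and $\log$ is the binary logarithm.

\begin{definition}[Deletion Oracle]\label{def:oracle}
Let $I$ be independent and $S\subseteq V\setminus I$. A \emph{deletion set} for $(I,S)$ is a set $T\subseteq S$ such that $I\cup(S\setminus T)$ is independent. Let $\tau_I(S)$ be the smallest size of a deletion set. An \emph{$\alpha$-deletion oracle} is a possibly randomized procedure that, given $(I,S)$, always returns a deletion set $T$ and satisfies
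\[
\E|T|\le \alpha\,\tau_I(S)+\eta|S|,\qquad\text{where }\eta:=\frac1{30\log n}.
\]
Its output depends only on $(I,S)$ and on fresh random bits.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\alpha\le n$ be a positive integer. In any independence system, a maximal independent set can be found with high probability in $O(\alpha^2\log^4 n)$ rounds. Each round consists either of at most $n$ independence tests, or of calls to an $\alpha$-deletion oracle with a common set $I$ and pairwise disjoint sets $S$.
\end{theorem}

The oracle is weak: it may return all of $S$ whenever $\tau_I(S)\ge|S|/\alpha$. It only has to repair sets that are already close to independent. This is often possible in parallel even when computing $\tau_I(S)$ is $\mathsf{NP}$-hard, as it is for feedback sets. By the lower bound of~\cite{KUW88}, independence tests alone would not suffice.

\subsection{Other Implications}

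\para{Minimal $k$-Edge-Connected Subgraphs} Gibbons et al.~\cite{GKRST91} gave an $\NC$ algorithm for minimal strongly connected spanning subgraphs. Kelsen and Ramachandran~\cite{KR95} did the same for $2$-edge-connectivity and for biconnectivity. We obtain an $\RNC$ algorithm for $k$-edge-connectivity, where $k$ is part of the input (Theorem~\ref{thm:conn}). We are not aware of an earlier polylogarithmic-time algorithm for general $k$.

\para{Distributed Symmetry Breaking in Hypergraphs} Kutten et al.~\cite{KNPR14} find a maximal independent set of a hypergraph in $O(\log^2n)$ rounds with messages of unbounded size. They leave open whether polylogarithmically many rounds suffice in the $\CONGEST$ model, where messages have $O(\log n)$ bits. Kuhn and Zheng~\cite{KZ18} settled the case of linear hypergraphs. We give a randomized algorithm for all hypergraphs (Theorem~\ref{thm:congest}).

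\subsection{Our Method, in a Nutshell}

\para{Rounding and Refilling} Our starting point is the hypergraph matching algorithm of Fischer, Ghaffari, and Kuhn~\cite{FGK17}. They begin with a fractional solution whose values are tiny, and they raise the values over logarithmically many levels. Each level loses a large part of the solution, and compounding these losses would leave almost nothing. Their key idea is to \emph{refill}: keep a portion of what the lossy rounding produced, go back to the part of the input that is still usable, and round again. We apply this idea with the deletion oracle as the lossy step.

\para{Lossy Doubling} Let $I$ be the current independent set. Suppose that we have $k$ disjoint color classes, any one of which could be added to $I$. This is a fractional extension of $I$ in which each colored element has value $1/k$. To double the values, we recolor the same elements at random with $k/2$ colors and let the oracle repair every class. One \emph{pass} starts from classes that are essentially singletons and doubles until two colors remain. On each level we \emph{commit} to $I$ a random $\delta$-fraction of one class. Then we refill: all discarded elements that can still be added to $I$ return for the next pass.

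\para{The Challenge} The analysis in~\cite{FGK17} uses the linear constraints of matchings. Fractional solutions can be added, and an edge is given up only when one of its vertices is half full. A general independence system has neither feature. Moreover, being discarded by the oracle says nothing about an individual element. If $S$ consists of disjoint cycles, an oracle with $\alpha=2$ may delete two vertices of each cycle, and any one of these could be put back.

\para{Charging Losses to Later Passes} We bound the loss in one pass by looking at the passes that follow. Consider the level on which the values are $p$. Each time an element reaches this level, it has just had a chance of about $\delta p$ to be committed. After about $1/\delta$ visits, these chances add up to more than $p$. We show that a random color class can then be coupled with the future of the algorithm so that it lies inside the \emph{final independent set}. Roughly speaking, the only exceptions are elements that are in their last $O(1/\delta)$ visits to the level. These exceptions form a deletion set. Hence, over $1/\delta^2$ passes, an optimal oracle would discard on average only an $O(\delta)$-fraction of the elements per level. For $\delta\approx1/(\alpha\log n)$, even our approximate oracle discards few elements on all levels together.

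\para{Related Techniques} Maintaining many disjoint independent sets and reducing their number goes back to the algorithm of Goldberg and Spencer~\cite{GS89} for graphs. Our coupling is similar in spirit to the soft local times of Popov and Teixeira~\cite{PT15}. The deletion oracles in Sections~\ref{sec:acyclic} and~\ref{sec:other} are assembled from known tools, which we credit where they are used. The new part is the reduction and its analysis.

\section{Maximal Independent Sets via Approximate Deletion}\label{sec:main}

This section proves Theorem~\ref{thm:main}. Given an independent set $I$, call an element $v\notin I$ \emph{free} if $I\cup\{v\}$ is independent. The set of free elements only shrinks as $I$ grows, and $I$ is maximal exactly when no element is free. The core is the following lemma.

\begin{lemma}\label{lem:halve}
Given an independent set with $w$ free elements, $O(\alpha^2\log^3n)$ rounds suffice to extend it to an independent set whose expected number of free elements is at most $w/2$.
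\end{lemma}

We describe the algorithm in Section~\ref{sec:alg}, bound the loss on one level in Section~\ref{sec:level}, and combine the levels in Section~\ref{sec:wrap}.

\subsection{The Rounding and Refilling Algorithm}\label{sec:alg}

Set
\[
L:=\lceil2\log n\rceil+3,\qquad \delta:=\frac1{100\alpha L},\qquad P:=\frac1{\delta^2},\qquad p_i:=2^{\,i-L-1}\quad(1\le i\le L).
\]
Then $p_1\le1/(8n^2)$, $p_L=1/2$, and $L\le6\log n$.

The algorithm makes $P$ passes. A pass begins with the \emph{refill}: using one round of independence tests, we let $U$ be the set of all currently free elements. Then, for the levels $i=1,\dots,L$, we perform the following step.
\begin{enumerate}
\item Give each element of $U$ an independent uniform color from $\{1,\dots,1/p_i\}$.
\item Call the oracle on $(I,S)$ for all nonempty color classes $S$ in parallel. Let $K\subseteq U$ consist of the elements that are in none of the returned deletion sets.
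\item Form $D$ by taking each element of $U$ independently with probability $\delta$. Let $B$ consist of the elements of $K\cap D$ that have color $1$.
\item Update $I\gets I\cup B$ and $U\gets K\setminus B$.
\end{enumerate}
Since $B$ lies in a single repaired class, $I$ stays independent. The algorithm uses $P(L+1)=O(\alpha^2\log^3n)$ rounds.

\para{Notation} Let $W$ be the set of elements that are free before the first pass, so $|W|=w$. Step $(t,i)$ is the step on level $i$ of pass $t$. We write $I_{t,i}$ and $U_{t,i}$ for $I$ and $U$ at its start, and $K_{t,i}$ and $B_{t,i}$ for the sets that it computes. Note that $U_{t,i}\subseteq W$. Let $I^*$ be the independent set after the last pass. For a set $X$, let $X(p)$ be a random subset that contains each element independently with probability $p$.

Define the \emph{optimal loss} of step $(t,i)$ as
\[
\lambda_{t,i}:=\frac1{p_i}\,\E_{S\sim U_{t,i}(p_i)}\big[\tau_{I_{t,i}}(S)\big].
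\]
It is determined by the history before the step. Given that history, each of the $1/p_i$ classes is distributed as $U_{t,i}(p_i)$. The guarantee of the oracle therefore gives
\begin{equation}\label{eq:loss}
\E\,|U_{t,i}\setminus K_{t,i}|\le\alpha\,\E[\lambda_{t,i}]+\eta w .
\end{equation}
Also, the first two parts of a step treat all colors alike. Hence, given the history before the step, every element $v$ satisfies
\begin{equation}\label{eq:commit}
\Pr[v\in B_{t,i}]=\delta p_i\Pr[v\in K_{t,i}].
\end{equation}

\subsection{The Loss on One Level}\label{sec:level}

The trivial bound on the total optimal loss of a level is $Pw=w/\delta^2$. We improve it by a factor of order $\delta$.

\begin{lemma}[Total Loss]\label{lem:total}
For every level $i\ge2$, we have $\sum_{t=1}^P\E[\lambda_{t,i}]\le15w/\delta$.
\end{lemma}

Fix $i\ge2$ for this subsection, and write $p:=p_i\le1/2$ and $q:=p_{i-1}=p/2$. We follow the elements that are committed on level $i-1$. Let $\Hist_t$ be the complete history before step $(t,i-1)$.

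For the analysis, we expose the outcome of step $(t,i-1)$ gradually. Fix an order of $W$. We first expose the bits $\one[v\in B_{t,i-1}]$ for $v\in W$, one at a time in this order. Only afterwards do we expose the coloring, the answers of the oracle, and the rest of the step. Define the \emph{chance} of $v$ in pass $t$ as
\[
\pi_t(v):=\Pr\big[\,v\in B_{t,i-1}\ \big|\ \Hist_t,\ B_{t,i-1}\cap\{u:u<v\}\,\big].
\]
This is the probability that the bit of $v$ is $1$, given everything exposed before it.

Lemma~\ref{lem:future} shows that only elements with little total chance ahead of them contribute to the optimal loss. Lemma~\ref{lem:smooth} shows that chances are rarely much larger than $\delta q$, so that they accumulate steadily.

\subsubsection{Rounding Along the Later Passes}

\begin{lemma}\label{lem:future}
Condition on any history before step $(t,i)$. Then
\[
\lambda_{t,i}\le\sum_{v\in U_{t,i}}\Pr\Big[\sum_{s=t+1}^P\pi_s(v)<2p\Big].
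\]
\end{lemma}

\begin{proof}
Write $J:=I_{t,i}$ and $U:=U_{t,i}$; both are fixed by the conditioning. For $x\in[0,1]^U$, let $g(x)$ be the expectation of $\tau_J(S)$ when $S$ contains each $v\in U$ independently with probability $x_v$. The function $g$ is affine in each coordinate.

We start with $x_v=p$ for all $v\in U$, so that $g(x)=p\lambda_{t,i}$. We then round $x$ as the algorithm continues. Whenever a bit $\one[v\in B_{s,i-1}]$ with $s>t$ and $v\in U$ is exposed, we let $\pi:=\pi_s(v)$ and $a:=\min\{\pi,x_v\}$, and we update
\[
x_v\gets
\begin{cases}
a/\pi&\text{if the bit is }1,\\[2pt]
(x_v-a)/(1-\pi)&\text{if the bit is }0.
\end{cases}
\]
A case with denominator zero has probability zero. The new value lies in $[0,1]$, and its conditional expectation is $a+(x_v-a)=x_v$. Since one coordinate changes at a time, $g(x)$ is a martingale. The final vector $x^*$ thus satisfies $\E[g(x^*)]=p\lambda_{t,i}$.

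The set $I^*$ is independent and contains $J$. Hence $S\setminus I^*$ is a deletion set for $(J,S)$, for every $S\subseteq U$. In every execution we therefore have
\[
g(x^*)\le\sum_{v\in U\setminus I^*}x_v^*.
\]
Consider $v\in U\setminus I^*$. All bits of $v$ are $0$. An update with $\pi\ge x_v$ sets $x_v$ to $0$, where it stays. An update with $\pi<x_v$ lowers $x_v$ by $\pi(1-x_v)/(1-\pi)$. So $x_v$ never exceeds $p\le1/2$, and this decrease is at least $\pi/2$. It follows that $x_v^*\le p$, and that $x^*_v=0$ if $\sum_{s>t}\pi_s(v)\ge2p$. Taking expectations and dividing by $p$ proves the lemma.
\end{proof}

\subsubsection{Large Chances Are Rare}

The oracle sees a whole color class, so its answers can leak information about which elements are in the class. The chance of an element could then be zero most of the time and huge on rare occasions. Committing only a $\delta$-fraction of the class limits this leak. Define the \emph{excess} of $v$ in pass $t$ as
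\[
e_t(v):=\frac1{\delta q}\,\E\big[\pi_t(v)\cdot\one[\pi_t(v)>8\delta q]\ \big|\ \Hist_t\big].
\]

\begin{lemma}\label{lem:smooth}
For every pass $t$ and every history $\Hist_t$, we have $\sum_{v\in W}e_t(v)\le\delta w$.
\end{lemma}

\begin{proof}
Condition on $\Hist_t$ and let $U:=U_{t,i-1}$. Elements outside $U$ have bit $0$ and chance $0$, so we ignore them. For $v\in U$, let $A_v$, $B_v$, and $D_v$ indicate that in step $(t,i-1)$ the element $v$ has color $1$, lies in $B$, and lies in $D$, respectively. All the variables $A_v$ and $D_v$ are mutually independent, with means $q$ and $\delta$, and $B_v\le A_vD_v$. We write $B_{<v}$ for $(B_u)_{u<v}$, and similarly $A_{<v}$ and $A_{\le v}$.

Let $a_v:=\Pr[A_v=1\mid B_{<v}]$. The variable $D_v$ is independent of the pair $(A_v,B_{<v})$, and so
\begin{equation}\label{eq:pia}
\pi_t(v)\le\delta a_v.
\end{equation}
Let $H$ denote entropy with natural logarithms. By the chain rule,
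\begin{align*}
\sum_vH(A_v)=H(A\mid D)&\le H(A,B\mid D)\\
&=\sum_vH(A_v\mid A_{<v},B_{<v},D)+\sum_vH(B_v\mid A_{\le v},B_{<v},D)\\
&\le\sum_vH(A_v\mid B_{<v})+\delta q\,|U|\ln2 .
\end{align*}
The last line uses that conditioning does not increase entropy, and that $B_v=0$ unless $A_v=D_v=1$. Now $H(A_v)-H(A_v\mid B_{<v})=\E[\mathrm{KL}(a_v\|q)]$, where
\[
\mathrm{KL}(a\|q):=a\ln\frac aq+(1-a)\ln\frac{1-a}{1-q}\ \ge\ 0.
\]
We conclude that $\sum_v\E[\mathrm{KL}(a_v\|q)]\le\delta qw$.

From $\ln z\ge1-1/z$ we get $\mathrm{KL}(a\|q)\ge a\ln(a/q)-a+q$. As $\ln8>2$, this is at least $a$ when $a>8q$. If $\pi_t(v)>8\delta q$, then $a_v>8q$ by \eqref{eq:pia}, and hence $\pi_t(v)\le\delta a_v\le\delta\,\mathrm{KL}(a_v\|q)$. Therefore
\[
\sum_ve_t(v)\le\frac1q\sum_v\E[\mathrm{KL}(a_v\|q)]\le\delta w.\qedhere
\]
\end{proof}

\subsubsection{Counting the Last Visits}

\begin{proof}[Proof of Lemma~\ref{lem:total}]
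For $v\in W$, let $t_v$ be the smallest $t\in\{1,\dots,P\}$ with $\sum_{s>t}\pi_s(v)<2p$. It exists because $t=P$ qualifies. Let $N(v)$ be the number of passes $t\ge t_v$ with $v\in K_{t,i-1}$. Since $U_{t,i}\subseteq K_{t,i-1}$, Lemma~\ref{lem:future} gives
\begin{equation}\label{eq:N}
\sum_{t=1}^P\E[\lambda_{t,i}]\le\sum_{v\in W}\E[N(v)].
\end{equation}

Fix $v$, and define
\[
X_t:=\one[v\in K_{t,i-1}],\qquad Y_t:=\min\Big\{1,\frac{\pi_t(v)}{8\delta q}\Big\},\qquad Z_t:=X_t-8Y_t.
\]
These variables are determined by the end of step $(t,i-1)$. By \eqref{eq:commit} and the definition of the excess,
\[
\delta q\,\E[X_t\mid\Hist_t]=\E[\pi_t(v)\mid\Hist_t]\le8\delta q\,\E[Y_t\mid\Hist_t]+\delta q\,e_t(v).
\]
Thus $\E[Z_t\mid\Hist_t]\le e_t(v)$. By the choice of $t_v$, we also have
\[
\sum_{t\ge t_v}Y_t\le1+\frac{2p}{8\delta q}=1+\frac1{2\delta}.
\]

The index $t_v$ is not a stopping time, so we control all suffixes of the sequence at once. Let $M_t:=\sum_{s\le t}(Z_s-\E[Z_s\mid\Hist_s])$, with $M_0=0$. This is a martingale. Since $Z_s\in[-8,1]$, each increment has variance at most $81/4$. Doob's $L^2$ maximal inequality gives
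\[
\E\Big[\max_{0\le t\le P}|M_t|\Big]\le2\sqrt{\E[M_P^2]}\le9\sqrt P=\frac9\delta.
\]
In every execution,
\[
N(v)=8\sum_{t\ge t_v}Y_t+\sum_{t\ge t_v}Z_t\le8+\frac4\delta+M_P+\max_{0\le t\le P}|M_t|+\sum_{t=1}^Pe_t(v).
\]
We take expectations, use $\E[M_P]=0$, and sum over $v$. By Lemma~\ref{lem:smooth}, the excesses contribute at most $P\delta w=w/\delta$. So the right side of \eqref{eq:N} is at most $w(8+14/\delta)\le15w/\delta$.
\end{proof}

\subsection{Wrap-up}\label{sec:wrap}

\begin{proof}[Proof of Lemma~\ref{lem:halve}]
Let $f$ be the number of free elements after the last pass. Then $f\le|U_{t,1}|$ for every $t$. An element of $U_{t,1}$ is discarded on some level, or is committed on a level below $L$, or belongs to $K_{t,L}$. Hence
\begin{equation}\label{eq:account}
Pf\le\sum_{t=1}^P\sum_{i=1}^L|U_{t,i}\setminus K_{t,i}|+\sum_{t=1}^P\Big(|K_{t,L}|+\sum_{i<L}|B_{t,i}|\Big).
\end{equation}
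The sets $B_{t,i}$ are disjoint subsets of $W$, and $\E|K_{t,L}|=(2/\delta)\,\E|B_{t,L}|$ by \eqref{eq:commit}. So the second term of \eqref{eq:account} has expectation at most $2w/\delta$.

For the first term we use \eqref{eq:loss}. Lemma~\ref{lem:total} covers the levels $i\ge2$. On level $1$ all elements of $U$ are free, so a nonempty class $S$ has $\tau_I(S)\le|S|-1\le\binom{|S|}2$. This gives $\lambda_{t,1}\le p_1w^2/2$. As $\alpha,w\le n$, we get $\alpha\lambda_{t,1}\le w/16$. Altogether,
\[
P\,\E[f]\le\frac{Pw}{16}+\frac{15\alpha Lw}\delta+PL\eta w+\frac{2w}\delta.
\]
Since $1/\delta=\delta P$ and $L\eta\le1/5$, we obtain
\[
\E[f]\le w\Big(\frac1{16}+\frac{15}{100}+\frac15+\frac2{100}\Big)\le\frac w2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start from $I=\emptyset$ and apply Lemma~\ref{lem:halve} repeatedly, $\lceil(c+1)\log n\rceil$ times. The expected number of free elements at the end is at most $n^{-c}$. By Markov's inequality, the final set is maximal with probability at least $1-n^{-c}$.
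\end{proof}

\section{Maximal Acyclic Subgraphs}\label{sec:acyclic}

We now prove Theorem~\ref{thm:acyclic}, for which we need to implement the oracle.

\begin{lemma}\label{lem:cycleoracle}
For problems (B) and (C) on graphs with at most $n$ vertices, there is an $O(\log^3n)$-deletion oracle that runs in $O(\log^6n)$ time with polynomially many processors.
\end{lemma}

We hit the short cycles using a fractional hypergraph matching, which accounts for the term $\alpha\tau_I(S)$. We hit the long cycles by carving random balls, which accounts for the term $\eta|S|$.

\subsection{Short Cycles via Fractional Hypergraph Matching}

The next lemma is the greedy fractional matching algorithm of~\cite[Section 2.1]{FGK17}, combined with the usual duality argument. What matters here is that it never needs a list of the hyperedges.

Let $\mathcal C$ be a family of at most $M\ge1$ hyperedges, with repetitions allowed. Each hyperedge is a nonempty multiset of at most $\ell$ elements of $S$. For $T\subseteq S$, let $\deg_T(v)$ be the total number of occurrences of $v$ in the hyperedges that avoid $T$.

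\begin{lemma}\label{lem:short}
Suppose that some set of $\tau$ elements meets all hyperedges of $\mathcal C$. Then we can find a set $T$ of at most $2\ell\tau$ elements that does so, in $O(\log(2\ell M))$ iterations. An iteration accesses $\mathcal C$ only through the numbers $\deg_T(v)$ for the current set $T$.
\end{lemma}

\begin{proof}
Start with $T=\emptyset$ and give each hyperedge $e$ the value $y_e=1/(\ell M)$. The \emph{load} of $v$ is the sum of $y_e$ over all occurrences of $v$; initially it is at most $1$. In each of $\lceil\log(\ell M)\rceil+1$ iterations, add to $T$ all elements of load at least $1/2$, and then double $y_e$ for all $e$ that avoid $T$. These hyperedges share a common value, so the numbers $\deg_T(v)$ suffice to update the loads.

Only loads below $1/2$ increase, and they at most double. So all loads stay at most $1$. A hyperedge that avoids $T$ at the start of the last iteration has $y_e\ge1$, and its elements then join $T$. Thus $T$ meets all hyperedges. Summing the loads over the given set of $\tau$ elements shows that $\sum_ey_e\le\tau$. Summing them over $T$ shows that $|T|/2\le\ell\sum_ey_e$.
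\end{proof}

\subsection{Long Cycles via Ball Carving}

We use the random partition of C\u{a}linescu, Karloff, and Rabani~\cite{CKR04}; see also~\cite{FRT04}. Let $X$ have at most $n$ elements and let $\rho$ be a positive integer. For $c,u\in X$, let $d_c(u)$ be a nonnegative integer or $\infty$, with $d_u(u)=0$.

To \emph{carve} $X$, choose a uniform order of $X$ and an independent uniform radius $R\in\{1,\dots,\rho\}$. The \emph{center} of $u$ is the first $c$ in the order with $d_c(u)\le R$. If this center has $d_c(u)=R$, we delete $u$. The remaining elements with a common center form a \emph{cluster}.

\begin{lemma}\label{lem:carve}
Carving has the following properties.
\begin{enumerate}
\item[(1)] Each element is deleted with probability at most $(1+\ln n)/\rho$.
\item[(2)] Let $C\subseteq X$ be nonempty. Suppose that for every $c\in X$, the elements of $C$ can be arranged cyclically so that $d_c(u')\le d_c(u)+1$ whenever $u'$ follows $u$. If no element of $C$ is deleted, then $C$ lies in one cluster.
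\end{enumerate}
\end{lemma}

\begin{proof}
For (1), list $X$ as $c_1,c_2,\dots$ by nondecreasing $d_c(u)$. If $u$ is deleted with center $c_j$, then $R=d_{c_j}(u)$, and $c_j$ precedes $c_1,\dots,c_{j-1}$ in the random order. This has probability at most $1/(\rho j)$. Now sum over $j$.

For (2), let $c$ be the earliest center of an element of $C$. If $u\in C$ has center $c$, then $d_c(u)\le R-1$. The next element $u'$ has $d_c(u')\le R$, so its center is not later than $c$ and must equal $c$. Continuing around $C$ proves the claim.
\end{proof}

\subsection{Wrap-up}

In the directed case we carve, around each vertex, the smaller of its in-ball and its out-ball. This device is familiar from work on feedback sets and directed decompositions~\cite{Sey95,BNW22}.

\begin{proof}[Proof of Lemma~\ref{lem:cycleoracle}]
Let $G$ be the input graph and $(I,S)$ the query. Set
\[
\rho:=\big\lceil\lceil\log n\rceil(1+\ln n)/\eta\big\rceil=O(\log^3n),\qquad\ell:=4\rho+3,\qquad M:=\ell n^{2\ell}.
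\]

\para{Directed Graphs} Define a directed graph $\Gamma$ on $S$, with loops allowed. It has an arc from $u$ to $v$ if $G$ has a walk of positive length from $u$ to $v$ whose inner vertices all lie in $I$. Since $G[I]$ is acyclic, $T$ is a deletion set exactly when $\Gamma-T$ is acyclic.

Apply Lemma~\ref{lem:short} to the closed walks $(v_1,\dots,v_j)$ of $\Gamma$ with $1\le j\le\ell$. Every deletion set meets each of them. If $Q$ is the adjacency matrix of $\Gamma-T$, then $\deg_T(v)=\sum_{j=1}^\ell j\,(Q^j)_{vv}$ for $v\notin T$. We obtain a set $T_1$ with $|T_1|\le2\ell\tau_I(S)$ such that $\Gamma-T_1$ has no closed walk of length between $1$ and $\ell$.

Next we run the following recursion, starting from $X=S\setminus T_1$. If $|X|\le1$, then $\Gamma[X]$ is acyclic and we stop. Otherwise, consider the out-ball and the in-ball of radius $\rho$ around a vertex $c$ in $\Gamma[X]$. They share only $c$, since another common vertex would give a closed walk of length at most $2\rho$. So the smaller ball has at most $(|X|+1)/2$ vertices. Let $d_c(u)$ be the distance in $\Gamma[X]$ from $c$ to $u$ if the out-ball is smaller, and from $u$ to $c$ otherwise. Carve $X$, and recurse on all clusters in parallel.

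A directed cycle of $\Gamma[X]$ satisfies the hypothesis of Lemma~\ref{lem:carve}(2): traverse it forwards or backwards, according to $c$. Hence it loses a vertex or lies in one cluster. By induction, the set $T_2$ of all deleted vertices meets every cycle of $\Gamma-T_1$. The quantity $|X|-1$ shrinks by a factor of at least $2$ in each recursive call, so a vertex takes part in at most $\lceil\log n\rceil$ carvings. Lemma~\ref{lem:carve}(1) gives $\E|T_2|\le\eta|S|$. We return $T_1\cup T_2$.

\para{Undirected Graphs} Here $G$ is a simple graph. Obtain a multigraph $\Gamma$ from $G[I\cup S]$ by contracting each tree of the forest $G[I]$ to one node. There are no loops, and no two contracted nodes are adjacent. A set $T\subseteq S$ is a deletion set exactly when $\Gamma-T$ has no cycle, where two parallel edges count as a cycle.

Consider the closed walks of $\Gamma$ of length between $1$ and $\ell$, written as sequences of oriented edges, in which no edge is followed cyclically by its own reverse. They include all cycles of length at most $\ell$. The edges of any such walk form a subgraph of minimum degree at least $2$, which contains a cycle. So every deletion set meets the walk. Apply Lemma~\ref{lem:short} to these walks, each viewed as the multiset of its vertices in $S$.

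To compute the degrees, let $Q$ be the matrix on the oriented edges of $\Gamma-T$ with $Q_{ab}=1$ if $b$ starts where $a$ ends and is not the reverse of $a$, and $Q_{ab}=0$ otherwise. Then $\deg_T(v)=\sum_{j=1}^\ell j\sum_a(Q^j)_{aa}$, where $a$ ranges over the oriented edges that leave $v$. We obtain $T_1$ with $|T_1|\le2\ell\tau_I(S)$ such that $\Gamma-T_1$ has no cycle of length at most $\ell$.

Now carve $X=S\setminus T_1$ once, with $d_c(u):=\lceil\mathrm{dist}_{\Gamma-T_1}(c,u)/2\rceil$. The set $T_2$ of deleted vertices has $\E|T_2|\le\eta|S|$. Suppose that a cycle avoids $T_1\cup T_2$. Its consecutive vertices from $X$ are at distance at most $2$, so by Lemma~\ref{lem:carve}(2) they all have the same center $c$. The whole cycle is then within distance $2\rho+1$ of $c$ in $\Gamma-T_1$. One of its edges is missing from a breadth-first search tree rooted at $c$. With the tree, this edge closes a cycle of length at most $4\rho+3=\ell$, a contradiction. So we can return $T_1\cup T_2$.

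\para{Running Time} In both cases $\alpha=2\ell=O(\log^3n)$. Lemma~\ref{lem:short} makes $O(\log^4n)$ iterations. Each computes the first $\ell$ powers of a matrix of polynomial size, and their entries have $O(\log^4n)$ bits. This takes $O(\log n\log\ell)$ time per iteration. Building $\Gamma$ takes $O(\log^2n)$ time by repeated squaring, and so does each of the $O(\log n)$ layers of carving. The total is $O(\log^6n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
We may take $n$ large enough that $\alpha\le n$. Acyclicity can be tested in $O(\log^2n)$ time. For (B) and (C), Theorem~\ref{thm:main} and Lemma~\ref{lem:cycleoracle} thus give $O(\log^{10}n)$ rounds of $O(\log^6n)$ time each.

Problem (A) is problem (B) in the line digraph. Its vertices are the arcs of $G$, and it has an arc from $a$ to $b$ if the head of $a$ is the tail of $b$. A set of arcs of $G$ contains a directed cycle exactly when it induces one in the line digraph.
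\end{proof}

\section{Other Implications: Connectivity, and Distributed Symmetry Breaking}\label{sec:other}

\subsection{Minimal $k$-Edge-Connected Spanning Subgraphs}

\begin{theorem}\label{thm:conn}
There is an $\RNC$ algorithm that, given $k\ge1$ and a $k$-edge-connected graph $G$, finds a $k$-edge-connected spanning subgraph from which no edge can be removed without losing this property.
\end{theorem}

\begin{proof}
Let $G$ have $\nu\ge2$ vertices and at most $n$ edges. Call a set $I$ of edges independent if $G-I$ is $k$-edge-connected. We need a maximal independent set. Independence can be tested in $\NC$, since minimum cuts can be found in $\NC$~\cite{KM97}. By Theorem~\ref{thm:main}, it remains to give a $2$-deletion oracle. We use the approximation algorithm of Khuller and Vishkin~\cite{KV94}, implemented with the algebraic method of~\cite{MVV87,NSV94}.

Given $(I,S)$, replace each edge of $G-I$ by two opposite arcs. They have cost $1$ if the edge is in $S$, and cost $0$ otherwise. Fix a root $z$. Call a set $F$ of arcs \emph{good} if
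\begin{enumerate}
\item[(i)] with directions ignored, $F$ is a disjoint union of $k$ spanning trees, and
\item[(ii)] exactly $k$ arcs of $F$ enter each vertex other than $z$.
\end{enumerate}
Let $F$ be good and let $X$ be a nonempty vertex set without $z$. Of the $k|X|$ arcs of $F$ with head in $X$, at most $k(|X|-1)$ lie inside $X$. So at least $k$ of them enter $X$, and they come from distinct edges. The edges underlying $F$ thus form a $k$-edge-connected spanning subgraph, and those in $S$ form a deletion set.

Conversely, Edmonds' theorem~\cite{Edm73} states that if at least $k$ arcs enter every such set $X$, then there are $k$ arc-disjoint spanning arborescences rooted at $z$. Apply it to the arcs of $G-I-(S\setminus T^*)$, where $T^*$ is a smallest deletion set. This gives a good set $F^*$ of cost at most $2\tau_I(S)$.

To find such a set, we build two matrices with $k(\nu-1)$ rows and one column per arc. Let $N:=\lceil4n/\eta\rceil$. The matrix $Q_1$ stacks $k$ copies of the signed incidence matrix without the row of $z$. Every column of every copy is scaled by an independent uniform number from $\{1,\dots,N\}$. The matrix $Q_2$ has $k$ rows for each vertex $v\ne z$. The $j$th arc entering $v$ has the entries $1,j,\dots,j^{k-1}$ in these rows, and all other entries are zero.

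For a set $F$ of $k(\nu-1)$ columns, $\det Q_2[F]\neq0$ exactly when (ii) holds. By Laplace expansion, $\det Q_1[F]$ is a nonzero polynomial in the scaling factors exactly when (i) holds, and its degree is at most $2n$. Let $\mathcal F$ be the family of sets $F$ for which both determinants are nonzero. All its members are good, and by the Schwartz--Zippel lemma $F^*\in\mathcal F$ except with probability $2n/N$.

Give each arc $a$ the weight $\omega_a:=(2nN+1)\,\mathrm{cost}(a)+\xi_a$, with independent uniform $\xi_a\in\{1,\dots,N\}$. A lightest member of $\mathcal F$ is also a cheapest one. By the isolation lemma~\cite{MVV87}, it is unique except with probability $2n/N$. By the Cauchy--Binet formula, its weight is then the lowest exponent of $x$ in
\[
\det\big(Q_1\,\mathrm{diag}(x^{\omega_a})\,Q_2^{\mathsf T}\big),
\]
and an arc belongs to it exactly when deleting that arc makes this term vanish. All these determinants can be computed in $\NC$~\cite{BCP83}. We test whether the result is a deletion set, and return $S$ if it is not. The two exceptional events have total probability at most $\eta$, so $\E|T|\le2\tau_I(S)+\eta|S|$.
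\end{proof}

\subsection{Distributed Symmetry Breaking in Hypergraphs}

A vertex set of a hypergraph is independent if it contains no hyperedge. Kutten et al.~\cite{KNPR14} consider two communication networks. In the \emph{server-client} model, vertices and hyperedges are processors, linked by incidence. In the \emph{vertex-centric} model, only the vertices are processors; each knows its hyperedges and is linked to the other vertices in them.

\begin{theorem}\label{thm:congest}
Let $n$ be a known upper bound on the numbers of vertices and hyperedges. In both models, a maximal independent set of any hypergraph can be found with high probability in $O(\log^9n)$ rounds with $O(\log n)$-bit messages.
\end{theorem}

\begin{proof}
A deletion set for $(I,S)$ is a subset of $S$ that meets every residual hyperedge $e\setminus I$ contained in $S$. Let $\ell:=\lceil(2/\eta)\ln(2n/\eta)\rceil=O(\log^2n)$. Apply Lemma~\ref{lem:short}, with $M=n$, to those residual hyperedges that have at most $\ell$ vertices. Add each vertex of $S$ to the resulting set independently with probability $\eta/2$. Finally, add all vertices of the residual hyperedges in $S$ that are still missed. The probability that any is missed is at most $n(1-\eta/2)^\ell\le\eta/2$. So this is a $2\ell$-deletion oracle.

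Each residual hyperedge is nonempty, and so it lies in at most one color class. The calls for all classes can therefore run simultaneously. In each iteration, every vertex announces its color and whether it is in $I$, $U$, and $T$. This determines whether a hyperedge takes part in a call, whether it is short, and whether it is hit. In the vertex-centric model each vertex evaluates this for its own hyperedges. In the server-client model each hyperedge evaluates it and replies with $O(1)$ bits. Loads are kept locally. Thus the calls take $O(\log n)$ communication rounds, and finding the free vertices takes $O(1)$. Theorem~\ref{thm:main} uses $O(\ell^2\log^4n)=O(\log^8n)$ rounds of these two kinds.
\end{proof}

\section{Open Problems}

Theorem~\ref{thm:main} turns questions about maximal solutions into questions about parallel approximation. We close with two problems that it does not resolve.

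\para{Derandomization} Are problems (A), (B), and (C) in $\NC$? The rounding of~\cite{FGK17} is deterministic, but ours relies on fully independent colors, both in Lemma~\ref{lem:future} and in Lemma~\ref{lem:smooth}. We do not know an efficiently computable estimator that could replace the function $g$.

\para{Maximal Planar Subgraphs} Can a maximal planar subgraph be found in $\RNC$? By Theorem~\ref{thm:main}, it would suffice to solve the following problem in $\RNC$, for some constant $c$. Given a planar graph and a set $S$ of new edges, with the promise that all but $|S|/\log^cn$ of them can be added while keeping the graph planar, add all but $\eta|S|$ of them.

\end{document}
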